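\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Map}{Map}
\newcommand{\Um}{\mathrm{Um}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\EL}{\mathrm{EL}}
\newcommand{\BA}{\mathbb A}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BR}{\mathbb R}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\KM}{\mathbf K^{M}}
\newcommand{\KMW}{\mathbf K^{MW}}
\newcommand{\bM}{\mathbf M}
\newcommand{\et}{\mathrm{et}}
\newcommand{\ol}{\overline}
\newcommand{\row}[1]{\langle #1\rangle}

\begin{document}

\begin{center}
{\bf\large Cancellation in rank $d-1$ over affine algebras of dimension $d$}
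\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Throughout, rings are commutative and Noetherian, and projective modules are
finitely generated of constant rank. A projective $A$-module $P$ is
{\it cancellative} if every projective module stably isomorphic to $P$ is
isomorphic to $P$.

Over a ring of dimension $d$, cancellation holds in rank $>d$, by Bass
\cite{Ba}. Over an affine algebra over an algebraically closed field it also
holds in rank $d$, by Suslin \cite{Su1}. For such algebras it can fail in rank
$d-2$: Mohan Kumar \cite{MK} gave smooth examples over every algebraically
closed field whenever $d-2$ is prime. The rank in between is the subject of
Suslin's cancellation conjecture (\cite{Ke}, Question 1.5; \cite{Fa},
Conjecture 1).

\begin{question}\label{q1}
Let $A$ be an affine algebra of dimension $d\geq 3$ over an algebraically
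closed field. Are all projective $A$-modules of rank $d-1$ cancellative?
\end{question}

Our starting point is the pair of main theorems of Keshari (\cite{Ke},
Theorems 3.5 and 3.7), which reduce cancellation to the case of free modules.

\begin{theorem}\label{kes}
Let $A$ be a ring of dimension $d$ such that $R^n$ is cancellative for all
finite extensions $R$ of $A$. Then all projective $A$-modules of rank $n$ are
cancellative, provided that either

$(i)$ $n=d$, or

$(ii)$ $n=d-1\geq 3$ and $A$ is an affine algebra over $\ol{\mathbb F}_p$.
\end{theorem}

Since then, (\ref{q1}) has been answered in the following cases.

\begin{theorem}\label{known}
Let $A$ be an affine algebra of dimension $d\geq 3$ over an algebraically
closed field $k$. A projective $A$-module $P$ of rank $d-1$ is cancellative if

$(i)$ $P$ is free, $1/(d-1)!\in k$, and $A$ is normal, and smooth when $d=3$
(Fasel, Rao and Swan \cite{FRS}), or

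$(ii)$ $k=\ol{\mathbb F}_p$ and $p\geq d\geq 4$ (Dhorajia and Keshari
\cite{DK}), or

$(iii)$ $A$ is smooth and $1/d!\in k$ (Fasel \cite{Fa}).
\end{theorem}

Fasel \cite{Fa} also announces work in progress with Rao and Swan on singular
threefolds in characteristic $\neq 2$. Real analogues of $(i)$ and $(iii)$ are
given by Banerjee, Fasel and Lerbet \cite{BFL}.

We prove the conjecture in full (\ref{main}).

\begin{theorem}\label{m1}
Let $A$ be an affine algebra of dimension $d$ over an algebraically closed
field. Then every projective $A$-module of rank $\geq d-1$ is cancellative.
\end{theorem}

Nothing is assumed about the singularities, the characteristic or the
determinant. Thus (\ref{kes}$(ii)$) holds over every algebraically closed
field, in every dimension, and without the hypothesis on finite extensions. The
theorem contains all of (\ref{known}), and Mohan Kumar's examples show that
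$d-1$ cannot be replaced by $d-2$.

Let $P$ have rank $d-1$ and let $v\in A\oplus P$ be unimodular. Choose a
hypersurface $Y\subset\Spec A$ off which $A$ is smooth and $P$ is free. The
proof has two steps.

The main step (\ref{move}) finds an automorphism of $A\oplus P$ that makes $v$
equal to $(1,0)$ along $Y$. Over $\ol{\mathbb F}_p$ this is done in
\cite{Ke,DK} with a stable range estimate that is special to that field.
Instead, we construct an automorphism over $Y$ and show that the obstruction to
lifting it is a torsion zero cycle on the double of $\Spec A$ along $Y$. Such a
cycle vanishes by Krishna's solution \cite{Kr} of Murthy's conjecture.

After this, the first coordinate of $v$ vanishes only at smooth points. The
second step (\ref{rel}) cuts down to a smooth surface, where we prove a
divisibility theorem valid in all characteristics (\ref{surface}).

Several ideas are borrowed. The double is the main tool of \cite{Ke}, and Binda
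and Krishna \cite{BK} used it to study zero cycles. The passage from matrices
to automorphisms of $A\oplus P$ comes from Lindel \cite{Li2} and Wiemers
\cite{Wi}. Cutting down by Bertini's theorem in order to extract roots is
Suslin's method, developed further in \cite{FRS}, and the outline of our second
step is that of \cite{DK}. The use of divisible cohomology groups and Postnikov
towers follows \cite{FRS,Fa}.

In Section 5 we derive a lifting criterion for automorphisms (\ref{auto}), and
remove the restrictions from Theorems 1.7 and 1.8 of \cite{Ke}.

Finally, one may ask whether the finite extensions can also be dropped from
(\ref{kes}$(i)$). Bhatwadekar \cite{Bh} showed that they cannot in general, but
that they can for $d=2$ and modules of trivial determinant. He asked whether
the latter statement persists in higher dimension (see \cite{Ke},
Question 1.4). It does not (\ref{real}).

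\begin{theorem}\label{m2}
For every even $d\geq 4$ there is a regular domain $A$ of dimension $d$ such
that $A^d$ is cancellative, while some projective $A$-module of rank $d$ with
trivial determinant is not.
\end{theorem}

\section{Preliminaries}

In Sections 2--5, $k$ is an algebraically closed field and an {\it affine
algebra} is a finitely generated $k$-algebra. The zero ring counts as smooth of
every pure dimension, and the unit ideal has infinite height.

For an element $v$ of a projective $A$-module $E$, put
$O(v)=\{\phi(v):\phi\in E^*\}$. The set $\Um(E)$ of {\it unimodular} elements
consists of those $v$ with $O(v)=A$. We write $\Um_r(A)$ for $\Um(A^r)$, and
$\Um_r(A,tA)$ for the set of unimodular rows congruent to $e_1=(1,0,\ldots,0)$
modulo $t$.

Let $E=A\oplus P$ and $e=(1,0)\in E$. For $q\in P$ and $\alpha\in P^*$ put
\[
\Delta_q(a,q')=(a,q'+aq),\qquad \Gamma_\alpha(a,q')=(a+\alpha(q'),q').
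\]
These automorphisms generate a group $\EL(E)$, and $v\sim w$ means that $v$ and
$w$ lie in one $\EL(E)$-orbit. The generators lift, so $\EL(E)\to\EL(E/IE)$ is
onto for every ideal $I$. If $\alpha(q)=0$, then
\begin{equation}\label{comm}
\Delta_q\Gamma_\alpha\Delta_q^{-1}\Gamma_\alpha^{-1}(a,q')=(a,q'+\alpha(q')q).
\end{equation}

We need three classical results. The first is from \cite{Ba}, the second from
\cite{Su1,Su2}, and the third from Quillen \cite{Qu} and Lindel \cite{Li1}.

\begin{theorem}\label{bass}
If $\operatorname{rank}P>\dim A$, then $\EL(A\oplus P)$ is transitive on
$\Um(A\oplus P)$, and $P$ is cancellative.
\end{theorem}

\begin{theorem}\label{suslin}
$(i)$ Over an affine algebra of dimension $d$, projective modules of rank
$\geq d$ are cancellative.

$(ii)$ If $(x_0,\ldots,x_n)$ is a unimodular row over any ring, then
$(x_0,\ldots,x_{n-1},x_n^{n!})$ is the first column of an invertible matrix.
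\end{theorem}

\begin{theorem}\label{ql}
Let $Q$ be a projective $A[T]$-module. If $Q_{\mathfrak m}$ is free for every
maximal ideal $\mathfrak m$ of $A$, then $Q$ is extended from $A$. If $A$ is
affine and $A_{\mathfrak m}$ is regular, then $Q_{\mathfrak m}$ is free.
\end{theorem}

For a reduced affine algebra $D$ of dimension $d$, let $F^dK_0(D)\subset K_0(D)$
be generated by the classes $[D/\mathfrak m]$, where $D_{\mathfrak m}$ is
regular of dimension $d$. The next result is Krishna's (\cite{Kr},
Corollary 1.5 of the arXiv version). It completes earlier work of Levine and
Srinivas.

\begin{theorem}\label{krishna}
If $D$ is a reduced affine algebra of dimension $d\geq 2$, then $F^dK_0(D)$ is
torsion-free.
\end{theorem}

Let $I$ be an ideal of $A$, and let a bar denote reduction modulo $I$. The
{\it double} of $A$ along $I$ is
\[
D=\{(a_1,a_2)\in A\times A:\ol a_1=\ol a_2\}.
\]
Through the diagonal it is a finite extension of $A$, so $\dim D=\dim A$. It is
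reduced if $A$ is. The first projection identifies $\Spec A\setminus V(I)$ with
an open subscheme of $\Spec D$. For a projective $A$-module $E$ and
$\gamma\in\Aut(\ol E)$, put
\[
M(E,\gamma)=\{(u_1,u_2)\in E\times E:\ol u_1=\gamma\,\ol u_2\}.
\]
By Milnor (\cite{Mi}, \S\S2--3), this is a projective $D$-module, and its
extension along either projection $D\to A$ is canonically $E$. We have
$M(E,1)=E\otimes_AD$. The Mayer--Vietoris homomorphism
$\partial:K_1(\ol A)\to K_0(D)$ kills the image of $K_1(A)$ and satisfies
\[
\partial[\gamma]=[M(E,\gamma)]-[M(E,1)].
\]
For free $E$ this is its definition, and the general case follows by adding a
complement to $E$.

\begin{lemma}\label{lift}
If $\partial[\gamma]=0$ and $E\otimes_AD$ is cancellative, then $\gamma$ lifts
to $\Aut(E)$.
\end{lemma}

\begin{proof}
The hypotheses give an isomorphism $M(E,1)\to M(E,\gamma)$. Extending it along
the two projections, we see that it has the form
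$(u_1,u_2)\mapsto(h_1u_1,h_2u_2)$ with $h_i\in\Aut(E)$. Taking $u_1=u_2$ gives
$\ol h_1=\gamma\ol h_2$. So $h_1h_2^{-1}$ lifts $\gamma$.
\end{proof}

We use Swan's Bertini theorem \cite{Sw1} in the following form.

\begin{lemma}\label{bertini}
Let $B$ be an affine algebra and let $X\subset\Spec B$ be open and smooth of
pure dimension $m\geq 1$. Let $a\in B$, and let $J$ be an ideal with $aB+J=B$.
Then for some $c\in J$ the scheme $X\cap\Spec B/(a+c)$ is smooth of pure
dimension $m-1$.
\end{lemma}

\begin{proof}
Let the $g_i$ generate $J$, let the $x_j$ generate the algebra $B$, and let $H$
be the $k$-span of the $g_i$ and $g_ix_j$. Let $x\in X$ be a closed point. If
$x\in V(J)$, then no $a+c$ vanishes at $x$. Otherwise
$H\to\mathcal O_x/\mathfrak m_x^2$ is onto, so the condition
$a+c\in\mathfrak m_x^2$ has codimension $m+1$ in $H$. The pairs $(x,c)$
satisfying it therefore form a closed set of dimension $<\dim H$, and a general
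$c\in H$ will do.
\end{proof}

The last two statements are used only in Section 3. We write $[X,Y]$ for
morphisms in the unpointed $\BA^1$-homotopy category over $k$, and $\KM_2$,
$\KMW_2$ for the unramified Milnor and Milnor--Witt $K$-theory sheaves.
Unmarked cohomology is Nisnevich cohomology. For strictly $\BA^1$-invariant
sheaves, such as these two, it agrees with Zariski cohomology. Part $(i)$ below
is from Asok, Hoyois and Wendt \cite{AHW}, and the rest is from Morel
(\cite{Mo}, Chapters 3 and 5--7). All parts hold in every characteristic.

\begin{theorem}\label{morel}
$(i)$ Let $X=\Spec S$ be smooth. Then $\SL_2(S)\to[X,\SL_2]$ is onto, and two
matrices have the same image exactly when they are $h(0)$ and $h(1)$ for some
$h\in\SL_2(S[T])$.

$(ii)$ The space $\SL_2\simeq\BA^2\setminus 0\simeq S^1\wedge\Gm^{\wedge 2}$ is
$\BA^1$-connected, $\pi_1^{\BA^1}(\SL_2)=\KMW_2$, and $\pi_2^{\BA^1}(\SL_2)$ is
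strictly $\BA^1$-invariant. The group of pointed homotopy classes of self-maps
of $\SL_2$ is $K_0^{MW}(k)=\BZ$, generated by the identity.

$(iii)$ Kernels and cokernels of maps of strictly $\BA^1$-invariant sheaves are
strictly $\BA^1$-invariant. The sections of such a sheaf over a connected
smooth scheme inject into its value on the function field.

$(iv)$ Let $X$ be a smooth surface and let $\bM$ be strictly $\BA^1$-invariant.
Then $H^2(X,\bM)$ is generated by the images of the groups $H^2_x(X,\bM)$ for
closed points $x$. A choice of parameters at $x$ gives isomorphisms
$H^2_x(X,\bM)\cong\bM_{-2}(k)\cong\Hom(\KMW_2,\bM)$, natural in $\bM$.
\end{theorem}

\begin{theorem}\label{ms}
Let $X$ be smooth over $k$ and let $\ell$ be a prime. Then $H^1(X,\KM_2)/\ell$
embeds in $H^3_{\et}(X,\mu_\ell^{\otimes 2})$ if $\ell\neq\operatorname{char}k$,
and in $H^1_{\et}(X,\Omega^2_{\log})$ if $\ell=\operatorname{char}k$.
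\end{theorem}

The first case is a consequence of the Merkurjev--Suslin theorem (\cite{Su3},
\S4). The second follows from the exact sequence of Zariski sheaves
$0\to\KM_2\xrightarrow{\ell}\KM_2\to\Omega^2_{\log}\to 0$ (see \cite{GS,GL})
and the injectivity of $H^1_{\rm Zar}\to H^1_{\et}$.

\section{Over smooth surfaces}

In this section $X=\Spec S$, where $S$ is a smooth affine algebra of pure
dimension $2$.

\begin{lemma}\label{div}
The groups $H^1(X,\KM_2)$ and $H^2(X,\KM_2)$ are divisible.
\end{lemma}

\begin{proof}
The second group is $CH_0(X)$. It is generated by the images of the Picard
groups of the normalizations of the curves in $X$. These are smooth affine
curves over $k$, so their Picard groups are divisible.

For the first group we apply (\ref{ms}). If $\ell\neq\operatorname{char}k$,
then $H^3_{\et}(X,\mu_\ell^{\otimes2})=0$, as $X$ is affine of dimension $2$.

Let $\ell=\operatorname{char}k$, and let $C$ be the Cartier operator on
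$\Omega^2$. It is additive and satisfies $C(f^\ell\omega)=fC(\omega)$. The
sequence
\[
0\to\Omega^2_{\log}\to\Omega^2\xrightarrow{1-C}\Omega^2\to 0
\]
is exact in the \'etale topology (\cite{Mil}, \S1). Since $X$ is affine,
$H^1_{\et}(X,\Omega^2_{\log})$ is the cokernel of $1-C$ on $\Omega^2_S$. We
show that it vanishes.

Choose algebra generators $x_i$ of $S$ and module generators $\omega_j$ of
$\Omega^2_S$. Let $V_r$ be the $k$-span of the $x^\alpha\omega_j$ with
$|\alpha|\leq r$. Choose $c$ such that $C(x^\delta\omega_j)\in V_c$ whenever all
$\delta_i<\ell$. Then $C(V_r)\subset V_{\lfloor r/\ell\rfloor+c}\subset V_r$
for $r\geq 2c$. The finite-dimensional space $V_r$ is the direct sum of a part
where $C$ is nilpotent and a part where $C$ is bijective. On the first, $1-C$
is invertible. As $k$ is algebraically closed, the second has a basis fixed by
$C$, and $1-C$ acts on each coordinate by the surjection
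$\lambda\mapsto\lambda-\lambda^{1/\ell}$. Since the $V_r$ exhaust $\Omega^2_S$,
the map $1-C$ is onto.
\end{proof}

The next lemma amounts to the standard vanishing of $I^3$ for $C_2$-fields. We
give a proof that includes characteristic $2$.

\begin{lemma}\label{mw}
The map $\KMW_2\to\KM_2$ is an isomorphism on the small Nisnevich site of $X$.
\end{lemma}

\begin{proof}
By (\ref{morel}$(iii)$) it suffices to treat a field $F$ of transcendence
degree $2$ over $k$. The map $K_2^{MW}(F)\to K_2^M(F)$ is onto, and its kernel
is generated by the elements $\eta[a][b][c]$. The hyperbolic element $h$
satisfies $\eta h=0$. So it is enough to prove that $[a][b][c]=0$ in the ring
$K_*^{MW}(F)/(h)$.

By (\cite{Mo}, \S3.1) this ring is commutative, and in it
\[
[uw]=[u]+[w]+\eta[u][w],\qquad [u^2]=0,\qquad [u][-u]=[u][1-u]=0.
\]
As $-1$ is a square, also $[u][u]=0$, and $[u][1+u]=0$ if $u\neq-1$. For any
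$\sigma$ in the ring, $G(\sigma)=\{u\in F^*:\sigma[u]=0\}$ is a subgroup
containing the squares.

We may assume that $a$ is not a square, so that $x^2+ay^2$ is anisotropic. The
group $G([a])$ contains $a$ and every $1+ay^2$, hence every nonzero value of
this form. By the Tsen--Lang theorem, the equation
$(x^2+ay^2)+b(z^2+aw^2)=ct^2$ has a nontrivial solution. So $u+bu'=ct^2$ with
$u,u'\in G([a])\cup\{0\}$ not both zero.

If $t=0$, then $b=-u/u'\in G([a])$ and we are done. Let $t\neq0$. The group
$G([a][b])$ contains $G([a])$ and $b$, so it contains $c$ if $uu'=0$. If
$uu'\neq 0$, put $b'=bu'/u$. Then $[a][b']=[a][b]$, so
$ct^2=u(1+b')\in G([a][b])$.
\end{proof}

\begin{proposition}\label{roots}
For every integer $m\neq 0$, each element of the group $[X,\SL_2]$ is an $m$-th
power.
\end{proposition}

\begin{proof}
Put $\bM=\pi_2^{\BA^1}(\SL_2)$. The $\BA^1$-localization $\mathcal G$ of
$\SL_2$ is a connected group object, so its classifying space $B\mathcal G$ is
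simply connected. Hence the third Postnikov stage $\mathcal B$ of $B\mathcal G$
lies in a fibre sequence
\[
\mathcal B\to K(\KMW_2,2)\to K(\bM,4).
\]
As $X$ has Nisnevich cohomological dimension $\leq 2$, we have
$[X,\SL_2]=\pi_1\Map(X,\mathcal B)$ and $H^3(X,\bM)=0$. We obtain an exact
sequence of groups
\[
H^2(X,\bM)\to[X,\SL_2]\to H^1(X,\KMW_2)\to 0.
\]
The first map has central image, being the boundary map from $\pi_2$ of the
base to $\pi_1$ of the fibre.

By (\ref{div}) and (\ref{mw}), the groups $H^i(X,\KMW_2)$ are divisible for
$i=1,2$. By the naturality in (\ref{morel}$(iv)$), the element of
$H^2_x(X,\bM)$ corresponding to $f:\KMW_2\to\bM$ is the image under $f_*$ of an
element of $H^2_x(X,\KMW_2)$. So $H^2(X,\bM)$ is generated by homomorphic
images of $H^2(X,\KMW_2)$, and is divisible too.

Given $\sigma\in[X,\SL_2]$, we can therefore write $\sigma=\zeta^m\tau^m$ with
$\zeta$ central. Then $\sigma=(\zeta\tau)^m$.
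\end{proof}

\begin{theorem}\label{surface}
Let $(a,b)\in\Um_2(S)$ and $N\geq1$. Then there is $w(T)\in\Um_2(S[T])$ with
$w(0)=(a,b)$ and $w(1)=(a',b'^N)$ for some $a',b'\in S$.
\end{theorem}

\begin{proof}
Let $(x,y)$ be the first column of the generic matrix over $k[\SL_2]$. The
unimodular pair $(x,y^N)$ is the first column of a matrix of determinant $1$,
which we view as a morphism $\mu:\SL_2\to\SL_2$. Multiplying on the right by
$\mu(1)^{-1}$, which fixes $e_1$, we may assume that $\mu(1)=1$.

By the Eckmann--Hilton argument, the group law on pointed self-maps in
(\ref{morel}$(ii)$) is induced by matrix multiplication. So $\mu$ is homotopic
to $\tau\mapsto\tau^m$ for some $m\in\BZ$. Under the equivalence
$\SL_2\to\BA^2\setminus0$ given by the first column, $\mu$ becomes
$(x,y)\mapsto(x,y^N)$. This map acts on
\[
H^1(\BA^2\setminus0,\KM_2)\cong H^2_{\{0\}}(\BA^2,\KM_2)=\BZ
\]
by flat pull-back of the cycle $[0]$, that is, by $N$. So $\mu$ is not
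homotopic to a constant, and $m\neq0$.

Choose $\sigma\in\SL_2(S)$ with first column $(a,b)$. By (\ref{roots}) and
(\ref{morel}$(i)$), there is $\tau\in\SL_2(S)$ such that $\sigma$, $\tau^m$ and
$\mu(\tau)$ have the same class in $[X,\SL_2]$. Hence some $h\in\SL_2(S[T])$
has $h(0)=\sigma$ and $h(1)=\mu(\tau)$. Take $w$ to be its first column.
\end{proof}

\section{Main Theorem}

In this section $A$ is an affine algebra, $P$ is a projective $A$-module of
rank $n\geq2$, $E=A\oplus P$ and $N=n!$.

A {\it frame} of $P$ at $t\in A$ consists of $p_1,\ldots,p_n\in P$ and
$\phi_1,\ldots,\phi_n\in P^*$ with $\phi_i(p_j)=t\delta_{ij}$. The $p_i$ then
form a basis of $P$ over every $A$-algebra in which $t$ is a unit. Given a
frame, we write
\[
\row{a_0,\ldots,a_n}=(a_0,\;a_1p_1+\cdots+a_np_n)\in E.
\]
The order ideal of this element contains $a_0,ta_1,\ldots,ta_n$. Hence
\begin{equation}\label{order}
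O(\row{a_0,\ldots,a_n})=(a_0,\ldots,a_n)\quad\text{if }a_0\in1+tA.
\end{equation}

\begin{lemma}\label{frame}
Let $I$ be a radical ideal with $\dim A/I\leq m$. Then $P$ has a frame at some
$t\in A$ such that $(A/I)_t$ is smooth of pure dimension $m$ and
$\dim A/(I+tA)<m$.
\end{lemma}

\begin{proof}
If $\dim A/I<m$, take $t=0$. Otherwise let
$\mathfrak p_1,\ldots,\mathfrak p_r$ be the generic points of the
$m$-dimensional components of $V(I)$. The module $P$ is free over the
semilocalization at these primes, and $A/I$ is smooth of dimension $m$ near
each of them. By prime avoidance there is $t\notin\bigcup\mathfrak p_i$ with
$P_t$ free and $(A/I)_t$ smooth of pure dimension $m$. Clearing denominators in
a basis of $P_t$ and its dual basis gives a frame at a power of $t$.
\end{proof}

In the next three lemmas a frame at $t$ is fixed.

\begin{lemma}\label{moves}
Let $a_0\in1+tA$. The $\EL(E)$-orbit of $\row{a_0,\ldots,a_n}$ is unchanged if
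we

$(i)$ add to $a_0$ an element of $t(a_1,\ldots,a_n)$, or

$(ii)$ add to some $a_i$, $i\geq1$, an element of the ideal generated by the
other entries.
\end{lemma}

\begin{proof}
For $(i)$ use the maps $\Gamma_{\lambda\phi_j}$, $\lambda\in A$. The ideal in
$(ii)$ is generated by $a_0$ and the $ta_j$ with $j\neq0,i$. Multiples of $a_0$
are added by $\Delta_{\lambda p_i}$. Multiples of $ta_j$ are added by
\eqref{comm} with $q=\lambda p_i$ and $\alpha=\phi_j$.
\end{proof}

\begin{lemma}\label{general}
Let $A_t$ be smooth of pure dimension $m$, and let $1\leq r\leq\min(m,n)$. Let
$v\in\Um(E)$ have first coordinate in $1+tA$. Then $v\sim\row{a_0,\ldots,a_n}$
for a row in $\Um_{n+1}(A,tA)$ such that $A/(a_0,\ldots,a_{r-1})$ is smooth of
pure dimension $m-r$.
\end{lemma}

\begin{proof}
Write $v=(a_0,q)$. The $p_i$ generate $P/a_0P$, so after applying some
$\Delta_{q'}$ we have $v=\row{a_0,\ldots,a_n}$. This row is unimodular by
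\eqref{order}.

Apply (\ref{bertini}) to $a_0$, the ideal $t(a_1,\ldots,a_n)$ and the open set
$\Spec A_t$. The new $a_0$ still lies in $1+tA$, so $V(a_0)\subset\Spec A_t$,
and $A/(a_0)$ is smooth of pure dimension $m-1$. For $i=1,\ldots,r-1$ in turn,
apply (\ref{bertini}) to the ring $A/(a_0,\ldots,a_{i-1})$, the element $a_i$
and the ideal $(a_{i+1},\ldots,a_n)$. Finally multiply $a_1,\ldots,a_n$ by
$1-a_0\in tA$. All these changes are allowed by (\ref{moves}).
\end{proof}

Let $U=k[x_0,\ldots,x_n,y_0,\ldots,y_n]/(\sum x_iy_i-1)$. By
(\ref{suslin}$(ii)$) we can fix $\beta(x,y)\in\GL_{n+1}(U)$ with first column
$(x_0,\ldots,x_{n-1},x_n^N)$. The constant matrix $\beta(e_1,e_1)$ fixes $e_1$.
Multiplying on the right by its inverse, we arrange that $\beta(e_1,e_1)=1$.

The following lemma is a variant of the construction in \cite{Wi} and
(\cite{Ke}, Lemma 3.3) which keeps track of the class in $K_1$.

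\begin{lemma}\label{complete}
Let $b\in\Um_{n+1}(A,tA)$. Then there are a row $c$ with $\sum b_ic_i=1$ and
$g\in\Aut(E)$ such that
\[
g(e)=\row{b_0,\ldots,b_{n-1},b_n^N},\qquad
[g]=[\beta(b,c)]\ \text{ in }K_1(A).
\]
\end{lemma}

\begin{proof}
Choose $c'$ with $\sum b_ic_i'=1$ and put $c=e_1+(1-b_0)c'$. Then
$\sum b_ic_i=1$ and $b\equiv c\equiv e_1$ modulo $t$. So $\beta(b,c)=1+tH$ for
some matrix $H$.

Define $\mathbf p:A^{n+1}\to E$ by $\mathbf p(a)=\row{a}$, and
$\phi:E\to A^{n+1}$ by $\phi(a_0,q)=(ta_0,\phi_1(q),\ldots,\phi_n(q))$. Then
$\phi\mathbf p=t$. Put $g=1+\mathbf pH\phi$. We have
$g\mathbf p=\mathbf p\,\beta(b,c)$, which gives the value of $g(e)$. Block row
and column operations reduce the endomorphism
\[
\begin{pmatrix}1&-\mathbf p\\ H\phi&1\end{pmatrix}
\]
of $E\oplus A^{n+1}$ both to $g\oplus1$ and to $1\oplus\beta(b,c)$. So $g$ is
invertible and has the stated class.
\end{proof}

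Next we compute the obstruction to lifting a matrix of the form $\beta(b,c)$.

\begin{lemma}\label{boundary}
Let $A$ be reduced of dimension $d=n+1$. Let $I$ be an ideal such that
$\Spec A\setminus V(I)$ is smooth, and let $D$ be the double of $A$ along $I$.
Let $b,c\in A^d$ satisfy $\sum b_ic_i\equiv1$ modulo $I$, and suppose that
$J=(b_0,\ldots,b_n)$ has height $\geq d$. Regard $A/J$ as a $D$-module through
the first projection. Then $[A/J]\in F^dK_0(D)$, and
$\partial[\beta(\ol b,\ol c)]$ is an integer multiple of $[A/J]$.
\end{lemma}

\begin{proof}
Since $I+J=A$, the module $A/J$ has finite length and is supported at points
where $D$ is regular of dimension $d$. This gives the first assertion. It also
shows that $b$ is a regular sequence at each of these points.

We compare with the smooth quadric
\[
W=k[x_0,\ldots,x_n,y_0,\ldots,y_n,z]\big/\big(\textstyle\sum x_iy_i-z(1-z)\big).
\]
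It is well known that $K_0(W)$ is generated by $[W]$ and $[W/(x,z)]$. We recall
the reason. For $0\leq i\leq d$ let $Z_i=V(x_0,\ldots,x_{i-1})$. For $i<d$ the
stratum $Z_i\setminus Z_{i+1}$ is the product of $\Gm$ and an affine space,
while $Z_d$ is the disjoint union of the affine spaces $V(x,z)$ and $V(x,1-z)$.
By the localization sequence, $K_0(W)=G_0(W)$ is generated by the structure
sheaves of the $Z_i$ and of these two components. As $x_0,\ldots,x_n$ is a
regular sequence, $[\mathcal O_{Z_i}]=0$ for $i\geq1$. In particular the two
components have opposite classes, and the claim follows.

Let $\mathcal F$ be the projective $W$-module obtained by gluing $W_z^d$ to
$W_{1-z}^d$ by means of $\beta(x,y/(z(1-z)))$. Comparing ranks, we get
\begin{equation}\label{univ}
[\mathcal F]-[W^d]=m\,[W/(x,z)]\quad\text{for some }m\in\BZ.
\end{equation}
Put $f=\sum b_ic_i$, so that $1-f\in I$. Define a homomorphism $W\to D$ by
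\[
x_i\mapsto(b_i,b_i),\qquad y_i\mapsto((1-f)c_i,0),\qquad z\mapsto(f,1).
\]
Then $D_{1-z}=A_{1-f}$, $D_z=A_f\times_{\ol A}A$ and $D_{z(1-z)}=A_{f(1-f)}$.
We pull back both sides of \eqref{univ}.

Let $M=M(A^d,\beta(\ol b,\ol c))$. The matrix
$\beta'=\beta(b,c/f)\in\GL_d(A_f)$ lifts $\beta(\ol b,\ol c)$. So
$(w_1,w_2)\mapsto(\beta'w_1,w_2)$ is an isomorphism $D_z^d\to M_z$. The first
projection gives an isomorphism $M_{1-z}\to D_{1-z}^d$. The transition matrix
between the two is $\beta'$, which is the image of the gluing matrix of
$\mathcal F$. Thus $M\cong\mathcal F\otimes_WD$, and the left side of
\eqref{univ} pulls back to $\partial[\beta(\ol b,\ol c)]$.

On the right side, $W/(x,z)=W_{1-z}/(x)$. Hence
$\operatorname{Tor}_j^W(W/(x,z),D)$ is the $j$-th Koszul homology of $b$ on
$A_{1-f}$. This vanishes for $j>0$. For $j=0$ it is $A/J$, because $f\in J$. So
the right side pulls back to $m[A/J]$.
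\end{proof}

We can now carry out the first step.

\begin{proposition}\label{move}
Let $A$ be reduced of dimension $d=n+1$. Let $I$ be a radical ideal such that
$\dim A/I\leq n$ and $\Spec A\setminus V(I)$ is smooth. Then for every
$v\in\Um(E)$ there is $g\in\Aut(E)$ with $g(v)\equiv e$ modulo $IE$.
\end{proposition}

\begin{proof}
A bar denotes reduction modulo $I$. We are free to change $\ol v$ by elements
of $\EL(\ol E)$, since they lift.

{\it Step 1: an automorphism over $\ol A$.} Apply (\ref{frame}) to $I$ with
$m=n$, to get a frame of $P$ at some $t\in A$. As $\dim\ol A/t\ol A<n$, by
(\ref{bass}) we may assume that $\ol v\equiv e$ modulo $t$. By (\ref{general})
over $\ol A$, with $m=r=n$, we may assume that
$\ol v=\row{\ol b_0,\ldots,\ol b_{n-1},\ol a}$. Here the row lies in
$\Um_{n+1}(\ol A,t\ol A)$, and $\ol A/(\ol b_0,\ldots,\ol b_{n-1})$ is a finite
product of copies of $k$.

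In this product $\ol a$ has an $N$-th root. Lift it to $\ol b_n\in\ol A$. After
multiplying by $1-\ol b_0$, we have $\ol b_n\in t\ol A$. By (\ref{moves}) we
may now assume that
\[
\ol v=\row{\ol b_0,\ldots,\ol b_{n-1},\ol b_n^{\,N}},\qquad
\ol b\in\Um_{n+1}(\ol A,t\ol A).
\]
By (\ref{complete}) there is $\gamma\in\Aut(\ol E)$ with $\gamma(e)=\ol v$ and
$[\gamma]=[\beta(\ol b,\ol c)]$ for some $\ol c$. It suffices to lift $\gamma$.

{\it Step 2: a zero cycle.} Lift $\ol b$ to a row $b$ over $A$ with
$b_0\in1+tA$. The ideal $J=(b_0,\ldots,b_n)$ is comaximal with $I$ and with
$tA$, hence with $tI$. For $i=0,\ldots,n$ in turn, add an element of $tI$ to
$b_i$ so that it avoids those minimal primes of $(b_0,\ldots,b_{i-1})$ which do
not contain $tI$. Then every prime containing $J$ but not $tI$ has height
$\geq d$. We still have $J+tI=A$, so $J$ has height $\geq d$.

Let $D$ be the double of $A$ along $I$. By (\ref{boundary}), $\partial[\gamma]$
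is a multiple of $[A/J]\in F^dK_0(D)$.

{\it Step 3: the cycle is torsion.} Put
\[
u=\row{b_0,\ldots,b_{n-1},b_n^N}\in E,\qquad J'=(b_0,\ldots,b_{n-1},b_n^N).
\]
Since $\ol u=\ol v$, the pair $(u,v)$ is an element of the rank $d$ module
$E_D=E\otimes_AD$. It has no zeros on the second copy of $\Spec A$, because $v$
is unimodular. By \eqref{order}, its zero scheme is therefore $\Spec A/J'$,
lying in the first copy and away from $V(I)$. This scheme is finite, and $D$ is
regular of dimension $d$ at its points. So the Koszul complex of $(u,v)$
resolves $A/J'$, and
\[
[A/J']=\sum_{i=0}^d(-1)^i[\wedge^iE_D^*]=0\quad\text{in }K_0(D).
\]
The sum vanishes because
$\wedge^iE_D^*\cong\wedge^iP_D^*\oplus\wedge^{i-1}P_D^*$. Since $b$ is a regular
sequence at each point of $V(J)$, the length of $A/J'$ there is $N$ times that
of $A/J$. Hence $N[A/J]=0$.

The ring $D$ is a reduced affine algebra of dimension $d$. By (\ref{krishna}),
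$[A/J]=0$, and so $\partial[\gamma]=0$. By (\ref{suslin}$(i)$), $E_D$ is
cancellative. Therefore $\gamma$ lifts, by (\ref{lift}). The inverse of a lift
is the required $g$.
\end{proof}

The second step is the following.

\begin{proposition}\label{rel}
Suppose that $P$ has a frame at $s$ and that $A_s$ is smooth of pure dimension
$n+1$. If $v\in\Um(E)$ has first coordinate in $1+sA$, then $E/Av\cong P$.
\end{proposition}

\begin{proof}
By (\ref{general}) with $r=n-1$, we may assume that $v=\row{a_0,\ldots,a_n}$,
where $a\in\Um_{n+1}(A,sA)$ and $S=A/(a_0,\ldots,a_{n-2})$ is smooth of pure
dimension $2$. By (\ref{surface}), some $w(T)\in\Um_2(S[T])$ joins the image of
$(a_{n-1},a_n)$ to the image of a pair $(b_{n-1},b_n^N)$ with
$b_{n-1},b_n\in A$. After multiplying by $1-a_0$, we have $b_{n-1},b_n\in sA$.

Lift $w$ to a pair $(f_1,f_2)$ over $A[T]$. Adding linear polynomials with
coefficients in $(a_0,\ldots,a_{n-2})$, we arrange that its values at $0$ and
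$1$ are exactly $(a_{n-1},a_n)$ and $(b_{n-1},b_n^N)$. By \eqref{order}, the
element
\[
v(T)=\row{a_0,\ldots,a_{n-2},f_1,f_2}\in E[T]
\]
is unimodular. So $Q=E[T]/A[T]v(T)$ is projective.

Let $\mathfrak m$ be a maximal ideal of $A$. If $a_0\notin\mathfrak m$, then
$Q_{\mathfrak m}\cong P_{\mathfrak m}[T]$ is free. If $a_0\in\mathfrak m$, then
$s\notin\mathfrak m$, so $A_{\mathfrak m}$ is regular. By (\ref{ql}), $Q$ is
extended from $A$. Hence $E/Av\cong E/Av(1)$.

The row $(a_0,\ldots,a_{n-2},b_{n-1},b_n)$ lies in $\Um_{n+1}(A,sA)$. By
(\ref{complete}), $v(1)=g(e)$ for some $g\in\Aut(E)$. Thus
$E/Av(1)\cong E/Ae=P$.
\end{proof}

\begin{theorem}\label{main}
Let $A$ be an affine algebra of dimension $d$ over an algebraically closed
field. Then every projective $A$-module of rank $\geq d-1$ is cancellative.
\end{theorem}

\begin{proof}
Rank $\geq d$ is covered by (\ref{suslin}$(i)$). Rank $0$ is trivial, and rank
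$1$ follows by taking determinants. So let $P$ have rank $n=d-1\geq2$.
Projective modules that are isomorphic modulo the nilradical are isomorphic, so
we may assume that $A$ is reduced.

Let $Q$ be stably isomorphic to $P$. By (\ref{suslin}$(i)$), $A\oplus Q\cong E$.
Hence $Q\cong E/Av$ for some $v\in\Um(E)$, and we may move $v$ by any
automorphism of $E$.

By (\ref{frame}) for the zero ideal, $P$ has a frame at some $s$ such that
$A_s$ is smooth of pure dimension $d$ and $\dim A/sA\leq n$. By (\ref{move}),
we may assume that $v\equiv e$ modulo $\sqrt{sA}$.

Now work over $A/sA$. There $v=(1-\nu,q)$ with $\nu$ nilpotent. Since $P$ has
positive rank, we can write $1=\sum_j\alpha_j(q_j)$ with $q_j\in P$ and
$\alpha_j\in P^*$. As long as the first coordinate is a unit, the maps
$\Delta_{q'}$ let us give the second coordinate any value. For each $j$ in
turn, make it $\nu q_j$ and apply $\Gamma_{\alpha_j}$. This adds the nilpotent
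element $\nu\alpha_j(q_j)$ to the first coordinate, which stays a unit and ends
up equal to $1$.

Lifting these operations to $A$, we may assume that the first coordinate of $v$
lies in $1+sA$. By (\ref{rel}), $Q\cong P$.
\end{proof}

\section{Over Laurent polynomial rings}

Doubles are usually not normal. Since (\ref{main}) allows arbitrary
singularities, it applies to them as well.

\begin{corollary}\label{auto}
Let $A$ be an affine algebra of dimension $d$, let $I$ be an ideal, and let $P$
be a projective $A$-module of rank $\geq d-1$. An automorphism $\gamma$ of
$P/IP$ lifts to $\Aut(P)$ if and only if $[\gamma]$ lies in the image of
$K_1(A)\to K_1(A/I)$.
\end{corollary}

\begin{proof}
The condition is clearly necessary. If it holds, then $\partial[\gamma]=0$. The
double $D$ is affine of dimension $d$, so $P\otimes_AD$ is cancellative by
(\ref{main}). Now apply (\ref{lift}).
\end{proof}

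The next result contains Theorems 1.7 and 1.8 of \cite{Ke}. Both assume
$1/d!\in k$. The first also assumes that the module is free, that $f$ is monic,
and that $f,f_1,\ldots,f_r$ is a regular sequence.

\begin{corollary}
Let $R$ be an affine algebra of dimension $d$, and let
$f,f_1,\ldots,f_r\in R[T]$.

$(i)$ Over $R[T,1/f]$ and over $R[T,f_1/f,\ldots,f_r/f]$, all projective
modules of rank $\geq d$ are cancellative.

$(ii)$ If $P$ is a projective $R[T,T^{-1}]$-module of rank $\geq d$, then every
automorphism of $P/(T-1)P$ lifts to $P$.
\end{corollary}

\begin{proof}
All these rings are affine of dimension $\leq d+1$. So $(i)$ follows from
(\ref{main}). Part $(ii)$ follows from (\ref{auto}), as evaluation at $T=1$
gives a split surjection $K_1(R[T,T^{-1}])\to K_1(R)$.
\end{proof}

\section{Over the real numbers}

This section is independent of Sections 3--5. The topological computation below
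is an instance of the method of James and Thomas \cite{JT} for counting vector
bundles in a stable class. The passage to a Noetherian ring follows Swan
\cite{Sw2}. We do not treat odd $d$.

Let $M=\mathbb P^d(\BR)$. Take the coordinate ring of the real affine variety
$\mathbb P^d_{\BR}\setminus\{\sum x_i^2=0\}$, and let $A$ be its localization at
the functions without zeros on $M$. Then $A$ is a regular domain of dimension
$d$, and its maximal ideals are the points of $M$. Let $L$ be the $A$-module
given by $\mathcal O(-1)$. The form $\sum x_i^2$ trivializes $L^{\otimes2}$.

A projective $A$-module $P$ gives a real vector bundle $P_M$ on $M$. By the
Stone--Weierstrass theorem, $P$ is dense in the continuous sections of $P_M$.
So every nowhere zero section is homotopic, through such sections, to a
unimodular element. Applying density to $\Hom(P,Q)$ shows that $P\cong Q$ if
and only if $P_M\cong Q_M$.

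\begin{theorem}\label{real}
Let $d\geq4$ be even. Then $A^d$ is cancellative. The module
$P=L\oplus L\oplus A^{d-2}$ has rank $d$ and trivial determinant, and is not
cancellative.
\end{theorem}

\begin{proof}
By (\ref{bass}), a stably free module of rank $d$ has the form $A^{d+1}/Av$.
Its bundle depends only on the homotopy class of $v/|v|:M\to S^d$. As $M$ is
not orientable, Hopf's theorem says that this class is determined by the degree
modulo $2$. Let $r_x$ be the reflection in the hyperplane orthogonal to
$x\in M$. The map $x\mapsto r_x(e_1)$ sends the hyperplane $x_0=0$ to $e_1$,
and its complement homeomorphically onto $S^d\setminus\{e_1\}$. So it has odd
degree. Both this map and the constant map lift to $O(d+1)$, so both give
trivial bundles. Hence $A^d$ is cancellative.

Now let $E=A\oplus P$ and $e=(1,0)$. Trivialize $P_M$ over a disc in $M$.
Choose a smooth unit section $v$ of $E_M$ that equals $e$ outside the disc and
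takes the value $-e$ exactly once, transversally. Then $E_M/\BR v\cong Q_M$ for
a projective module $Q$ with $A\oplus Q\cong E$.

Suppose that $Q\cong P$. Then $g(e)=v$ for some automorphism $g$ of $E_M$. Glue
the ends of $E_M\times[0,1]$ by $g$ to get a bundle $E_g$ of rank $d+1$ on
$M\times S^1$. The section $(1-\lambda)e+\lambda v$, $\lambda\in[0,1]$,
descends to $E_g$. It has exactly one zero, which is nondegenerate. So the top
Stiefel--Whitney class $w_{d+1}(E_g)$ is nonzero.

We compute this class in a second way. Write
\[
H^*(M\times S^1,\BZ/2)=(\BZ/2)[\xi,\theta]/(\xi^{d+1},\theta^2).
\]
Choose a bundle $E'$ on $M$ with $E_M\oplus E'$ trivial, and let $F$ be the sum
of $E_g$ and the pull-back of $E'$. Then $F$ is trivial on $M\times\{0\}$.
Hence, for some $\epsilon_i\in\BZ/2$,
\[
w(F)=1+\theta\sum_{i=0}^d\epsilon_i\xi^i,\qquad w(E_g)=(1+\xi^2)\,w(F).
\]
In particular $w_{d+1}(E_g)=(\epsilon_d+\epsilon_{d-2})\theta\xi^d$.

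Since $\theta^2=0$, Wu's formula reduces to
$Sq^jw_{i+1}(F)=\binom ijw_{i+j+1}(F)$. Also
$Sq^j(\theta\xi^i)=\binom ij\theta\xi^{i+j}$. So $\epsilon_i=\epsilon_{i+j}$
whenever $\binom ij$ is odd and $i+j\leq d$. For even $i$ with $2\leq i\leq d$
this gives $\epsilon_i=\epsilon_{i/2}$. For odd $i$ with $3\leq i<d$ it gives
$\epsilon_i=\epsilon_{i+1}=\epsilon_{(i+1)/2}$. By induction,
$\epsilon_1=\cdots=\epsilon_d$. As $d\geq4$, we get $w_{d+1}(E_g)=0$, a
contradiction.
\end{proof}

\end{document}
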